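\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\cH{{\mathcal H}}
\def\cA{{\mathcal A}}
\def\Ob{\overline\Omega}
\def\vol{{\rm vol}}
\def\CY{Calabi--Yau\ }

\begin{document}

\title{Calabi--Yau threefolds with a given cubic form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the simply connected smooth Calabi--Yau threefolds with a given cup-product cubic form on their integral second cohomology form a bounded family. No assumption is made on the Picard number, on the singularities of the cubic, or on the second Chern class. In particular each homotopy type contains only finitely many families. Boundedness was known when the second Chern class is specified as well, by work of Wilson for Picard number two and of Li for higher Picard number. The proof studies cancellation among the classes of non-movable surfaces, using the Hodge index theorem and Schmidt's subspace theorem.
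\end{abstract}

\maketitle

\section*{Introduction}

By a \CY threefold we mean a simply connected smooth complex projective threefold $X$ with trivial canonical class. The lattice $H^2(X,\Z)$ carries the cubic form $D\mapsto D^3$ and the linear form $D\mapsto c_2(X)\cdot D$. Wilson \cite{Wil} asked whether these two forms determine $X$ up to a bounded family, and proved that they do when the Picard number $\rho$ is two. He obtained partial results for $\rho=3$ in \cite{Wil3,WilT}. Li \cite{Li1,Li2} has recently answered the question for all $\rho\ge3$. We show that the linear form is not needed.

\begin{thm}
The \CY threefolds $X$ for which $H^2(X,\Z)$, with its cup-product cubic form, lies in a given isomorphism class form a bounded family.
\end{thm}

A bounded family of smooth threefolds has finitely many deformation types, so we have the following consequence.

\begin{cor}
Each homotopy type contains only finitely many deformation types of \CY threefolds. The cubic form determines, up to finitely many possibilities, the diffeomorphism type of $X$ and the orbit of $c_2(X)$ under the automorphisms of the form.
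\end{cor}

The earlier theorems give finiteness within a diffeomorphism type. This is weaker, since the homotopy type of a 6-manifold only detects $p_1=-2c_2$ modulo a fixed integer \cite{Wall}. Theorem 0.1 also shows that all \CY threefolds form a bounded family if and only if finitely many cubic forms occur. We do not decide whether that is so, and our bounds are not effective.

The closest earlier work is \cite{Li2}. The part of its argument in which the ample classes tend to a smooth point of the cubic is set up with only the cubic form fixed (\cite{Li2}, \S2.3), so the case of Theorem 0.1 with no real singular point may well be implicit there. The estimate for flopping curves at the end of Section 7 is Li's, and he proves a form of Lemma 6.1(ii) for isolated singular points. Covering curves of exceptional divisors are used by Xu \cite{Xu} much as in Section 2. Diophantine finiteness theorems were applied to the cubic forms of threefolds by Cascini and Tasin \cite{CT}.

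Call $X$ \emph{fibred} if it has a morphism with connected fibres onto a curve or surface. As in \cite{Li2}, we dispose of such threefolds by two recent results, both at present preprints.

\smallskip
\noindent{\bf Theorem A} (a special case of \cite{OAI}). \emph{A nef rational class on a \CY threefold is semi-ample.}

\noindent{\bf Theorem B} (\cite{EFGMS}, Corollary 1.2). \emph{The fibred \CY threefolds form a bounded family.}
\smallskip

\noindent They are needed only when the cubic has a real singular point at which its Hessian matrix has rank at most two.

The plan of the proof is as follows. A class $D$ in the appropriate component of the positive index cone is big (Section 3), and we must bound its volume and its movable part. If this fails along a sequence of threefolds, then a bounded class is a sum of unbounded movable classes and multiples of non-movable surfaces. In Sections 4 and 5 we show that such cancellation essentially occurs only along the vertex of a hyperplane section of the cubic which is a cone. Section 6 deals with the singular points which can lie on such a vertex, and Section 7 excludes the remaining cancellation. The bound $E^3\le9$ for a non-movable surface takes the place of $c_2$: it forces the class of $E$ to approximate the vertex too well.

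\section{Preliminaries}

Put $\Lambda=H^2(X,\Z)$, $V=\Lambda\otimes\R$ and $F(u)=u^3$. We regard $u\cdot w$ as a linear form on $V$, and write $q_u$ for the quadratic form $w\mapsto u\cdot w^2$ and for its polarization. A class $u\ne0$ is \emph{singular} if $u^2=0$. Let $\cH$ be the set of $u$ for which $q_u$ has at most one positive eigenvalue. By the Hodge index theorem, $\cH$ contains all prime divisors and all \emph{movable} classes, meaning classes in the closed movable cone. Two elementary facts will be used without comment.

\smallskip
(a) If $q_u$ is semi-definite on $\ker\ell$, and $w\in\ker\ell$ has $q_u(w)=0$, then $u\cdot w\in\R\ell$.

(b) If $u\in\cH$, $q_u(w)\ge0$ and $u\cdot w\neq0$, then $q_u\le0$ on $\ker(u\cdot w)$.
\smallskip

The letter $\omega$ denotes an ample class. The form $q_\omega$ is \emph{Lorentzian}, that is, of signature $(1,\rho-1)$. We call $u$ \emph{forward} if $q_\omega(u)\ge0$ and $u\cdot\omega^2\ge0$. A movable class $P$ is forward, and $P\cdot\omega$ is non-negative on pseudo-effective classes.

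Flops preserve smoothness \cite{Kol}, and we identify the lattices of the various models. By \cite{Wil}, \S1, the two forms change under a flop by
\begin{equation}\label{flop}
F'=F-\sum\gamma^3,\qquad c_2'=c_2+2\sum\gamma,
\end{equation}
where $\gamma$ runs over a non-empty list of integral linear forms, all positive multiples of the class of the flopping curve.

A pseudo-effective class $B$ has a $\sigma$-decomposition $B=P+N$, with $P=P(B)$ movable and $N=N(B)$ effective with at most $\rho$ components (\cite{Nak}, Chapter III). We have $N(B+t\omega)\le N$, with convergence as $t\downarrow0$, and $N(P+N')=N'$ for every effective $N'$ supported on $N$.

Suppose $B$ is big. Then $P$ becomes nef after a sequence of flops directed by $P$ \cite{Kaw}. We take these with scaling of $\omega$, so that all the forms $\gamma$ which occur satisfy $\gamma(P)<0<\gamma(\omega)$. Let $g=g_B$ be the square of $P$ on the final model. By \eqref{flop} and the Hodge index theorem on that model,
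\begin{equation}\label{grad}
P^2=g+\sum\gamma(P)^2\gamma,\qquad q_P+\sum|\gamma(P)|\gamma^2\le g^2/\vol(B).
\end{equation}
We recall from \cite{BFJ} that $3g$ is the derivative of $\vol$ at $B$. It is non-negative on pseudo-effective classes and zero on the components of $N$, and $g(B)=\vol(B)$. Also $g_B(\omega)$ increases with $B$, and $\vol(B)^2\vol(B')\le g(B')^3$ for big $B'$. From \eqref{grad} and a passage to the limit,
\begin{equation}\label{qP}
q_{P(B)}(B)\le\vol(B)\quad\text{for every pseudo-effective }B.
\end{equation}

\begin{prop}
For given $C$, the \CY threefolds carrying a big movable integral class $P$ with $\vol(P)\le C$ and $P^3\ge-C$ form a bounded family.
\end{prop}

\begin{proof}
By \eqref{flop}, $\sum|\gamma(P)|^3=\vol(P)-P^3\le2C$. On the model where $P$ is nef, $h^0(P)\le C+3$ by \cite{Fuj}, so Riemann--Roch and vanishing bound $c_2\cdot P$ there. By \eqref{flop}, the pair $(P^3,c_2(X)\cdot P)$ takes finitely many values. Proposition 1.1 of \cite{Wil} says that these two numbers, for a big movable integral class, determine $X$ up to a bounded family.
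\end{proof}

We shall argue with sequences, suppressing the index $n$ and passing freely to subsequences. Thus a bounded sequence in a lattice may be assumed constant. We fix a norm on $V$, and the \emph{direction} of a sequence $u$ is $\lim u/|u|$. The symbols $O$, $o$, $\lesssim$ and $\asymp$ refer to $n\to\infty$.

\section{Non-movable surfaces}

Let $E$ be a prime divisor whose class is not movable. Any sequence of flops directed by $E$ leads to a model $X'$ with a primitive contraction of the transform $E'$. The surface $E'$ is a generalised del Pezzo surface or a conic bundle, and $(E')^3\le9$ (see \cite{WilKC}, \cite{Wil} \S2 and \cite{Li2} \S2.1). It is covered by contracted curves of a class $\ell$ with $-4\le\ell(E)<0$; in the del Pezzo case, apply \cite{MM} to the normalization. If two non-proportional classes $\ell',\ell''$ arise in this way, we fix such a pair and put $\ell_E=\ell'+\ell''$. Otherwise we put $\ell_E=\ell$.

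\begin{lem}
{\rm(i)} We have $-8\le\ell_E(E)<0<\ell_E(\omega)$, and $\ell_E$ is non-negative on all other prime divisors and on movable classes.

{\rm(ii)} $q_E\le0$ on $\ker\ell_E$. In particular $\ell_E$ vanishes on the radical of $q_E$.

{\rm(iii)} If $Z$ is effective, does not contain $E$ and has $\ell_E(Z)=0$, then $q_E(E+Z)\le9$.
\end{lem}

\begin{proof}
Part (i) holds because the curves cover $E'$. By \eqref{flop} we have $q_E\le q_{E'}$, and $q_{E'}$ vanishes on $\ker\ell$. So each $\ell$ is positive on the component of $\{q_E>0\}$ containing $\omega$, which gives (ii). In (iii), the curves in $Z\cap E'$ are contracted, so $q_{E'}(E+Z)=(E')^3+2(E')^2\cdot Z\le9$.
\end{proof}

Consider a finite set $I$ of integral pairs $(E_i,\ell_i)$ such that $-8\le\ell_i(E_i)<0$, $\ell_i(E_k)\ge0$ for $i\ne k$, and $q_{E_i}\le0$ on $\ker\ell_i$. Call $I$ \emph{negative} if every $\ell_i$ is negative on some effective combination of the $E_k$. Then $-(\ell_i(E_k))$ is a non-singular M-matrix: its inverse has non-negative entries, its determinant is at most $8^{|I|}$, and all subsets of $I$ are negative. A set of non-movable surfaces is negative if the $\ell_i$ vanish on a common big class, as one sees by writing that class as ample plus effective.

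For $I$ negative we have $V=U_I\oplus W_I$, where $U_I$ is spanned by the $E_i$ and $W_I=\bigcap\ker\ell_i$. Let $\pi_I$ be the projection to $W_I$. If $\ell_i(G)\ge0$ for all $i\in I$, then
\begin{equation}\label{proj}
\pi_IG-G\text{ is effective},\qquad q_{\pi_IG}\le q_G\text{ on }W_I.
\end{equation}
The cone $\cA_I=\{z\in U_I:\ell_i(z)\le0\text{ for all }i\}$ is generated by the effective classes $z_k=\pi_{I\setminus\{k\}}E_k$. Their coefficients have bounded denominators, and $-8\le\ell_k(z_k)<0$. Moreover,
\begin{equation}\label{cow}
\text{if }z=\sum c_iE_i\in\cA_I,\text{ then }z-c_kz_k\text{ is effective.}
\end{equation}

\begin{lem}
There is an integer $\kappa>0$, depending only on $\rho$, such that $\kappa N(B)$ is integral for every pseudo-effective $B\in\Lambda$. Hence $\vol(B)\ge\kappa^{-3}$ if $B\in\Lambda$ is big.
\end{lem}

\begin{proof}
Suppose $B$ is big. The components $E_i$ of $N$ are exceptional for the contraction defined by $P$ on its nef model. Flops directed by $E_i$ over this contraction produce a covering class $\ell_i$ as above, with $\ell_i(P)=0$. The matrix $-(\ell_i(E_k))$ is again a non-singular M-matrix, so the equations $\ell_i(N)=\ell_i(B)$ bound the denominators. In general, each coefficient of $N(kB+\omega)$, for $\omega$ integral, is a convex function of the integer $k$ with values in $\kappa^{-1}\Z$. Its limiting slope is the corresponding coefficient of $N(B)$.
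\end{proof}

\begin{lem}
If $Z\ne0$ is effective and supported on $N(B)$, and $\ell_E(Z)=0$ for all components $E$ of $Z$, then $Z^3\ne0$.
\end{lem}

\begin{proof}
Otherwise $q_E(Z)=0$ for every component $E$. We claim that all the classes $\ell$ attached to $E$ vanish on $Z$. This is clear if $\ell_E=\ell$. In the other case, $\ell'$ and $\ell''$ cannot have opposite signs on the isotropic vector $Z$, so both vanish. Then $E\cdot Z\in\R\ell'\cap\R\ell''=0$, and the claim follows.

Since $Z$ is not nef, it is negative on an extremal ray, and so is some component $E$. Begin the construction of $\ell$ with this ray. If the ray is divisorial, then $\ell(Z)<0$. If it is small, \eqref{flop} gives $q_{E'}(Z)>0$, so again $\ell(Z)\ne0$.
\end{proof}

\section{The positive index cone}

Following \cite{Wil}, let $\Omega$ be the connected component of $\{A:A^3>0,\ q_A\text{ Lorentzian}\}$ which contains the ample cone. For given $F$ there are finitely many possibilities for $\Omega$, and triple products of its elements are positive (\cite{Wil}, Lemmas 3.1--3.3). For $A,B\in\Omega$, both $q_A$ and $q_B$ are negative definite on $\ker(A\cdot B)$, so $\Omega$ is convex. The elements of $\Ob$ are forward.

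\begin{lem}
For $A\in\Ob$ we have $\vol(A)\ge A^3$.
\end{lem}

\begin{proof}
Normalize $\omega^3=1$. Suppose that $F-\vol$ has a positive maximum $\mu$ on the compact set $\{A\in\Ob:A\cdot\omega^2=1\}$, attained at $A$. Then $A\ne\omega$, and the Hodge inequalities give
\begin{equation}\label{hodge}
0<A^3\le(A^2\cdot\omega)^2<A^2\cdot\omega.
\end{equation}
So $F$ increases as $A$ moves towards $\omega$, and $A$ must be pseudo-effective. Write $A=P+N$.

We claim that $A^2\cdot E\le\mu\,\omega^2\cdot E$ for each component $E$ of $N$. We may assume $q_E(A)>0$. On $\ker A^2$ we have $q_A\le0$ and $q_E\le(A\cdot E)^2/q_E(A)\le-Cq_A$ for some $C$, and similarly $q_\omega<-Cq_A$. Hence $q_{A+tE+\epsilon\omega}$ is negative definite there for small $t\ge0$ and $\epsilon>0$, so that $A+tE\in\Ob$. As $\vol(A+tE)=\vol(A)$, the claim follows from maximality.

By \eqref{qP}, we get $\mu\le A^2\cdot N\le\mu\,\omega^2\cdot N$. This forces $P=0$, and then $\mu=A^3$. For small $t>0$, write $A+t\omega=P_t+N_t$. The support of $N_t$ is that of $N=A$, so $g_{A+t\omega}(A)=0$, and $q_{P_t}(A)\le0$ by \eqref{grad}. Therefore $A^3+tA^2\cdot\omega\le A^2\cdot N_t\le(1+t)A^3$, contradicting \eqref{hodge}.
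\end{proof}

\begin{lem}
Let $L\in\Ob$ be a non-zero rational class such that $L^2$ is non-negative on movable classes. Then either $L$ is big or $X$ is fibred.
\end{lem}

\begin{proof}
Suppose that $L=P+N$ is not big. If $P=0$, then $g_{L+t\omega}(L)=0$ for small $t$ as above, so $\vol(L+t\omega)$ is proportional to $t^3$. This contradicts Lemma 3.1. So $P$ is non-zero, and it is rational by Lemma 2.2. Flops directed by $P$ terminate, by \eqref{flop} and because $c_2\cdot P\ge0$ on every model (\cite{Wil}, Remark 1.2). By Theorem A, $P$ defines a fibration on the final model $X'$.

We have $P\cdot L^2\ge0$ on $X$, and $P\cdot L^2\le0$ on $X'$ by \eqref{qP}. So \eqref{flop} shows that $L$ is trivial on all the flopping curves, and that $P\cdot L^2=0$ on $X'$. There $P^2\cdot N=0$, as $L$ is not big, and thus $P\cdot N^2=0$.

It follows that the components of $N$ map to points. Indeed, over a curve, a multiple of $N$ would otherwise move on the general K3 or abelian fibre. Over a surface, Zariski's lemma would make $N$ a multiple of the full fibre over the generic point of some curve. Either conclusion contradicts $N(kP+N)=N$ for $k\gg0$.

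If there were any flops, the last flopped curve on $X'$ would be positive on $P$ and negative on $N=L-P$. It would then lie in $N$, on which $P$ is trivial. So $X'=X$.
\end{proof}

From now on, when we consider a sequence of threefolds, we identify their lattices so that $F$ and $\Omega$ are constant. We fix an integral class $D\in\Omega$, choose ample classes $\omega=\omega_n$ of norm one, and put
\[
v=\lim\omega,\qquad m=\lim\omega^2/|\omega^2|.
\]
Note that $|\omega^2|\asymp D\cdot\omega^2$, since $\omega^2$ is positive on $\Omega$.

\begin{lem}
If a fixed class $e$ is forward for all $n$, with $m(e)=0$ and $e\cdot v\ne0$, then $m$ is proportional to $e\cdot v$.
\end{lem}

\begin{proof}
The form $e\cdot v$ is non-negative on $\Omega$, so $e\cdot v\cdot D>0$. Let $u\in\ker(e\cdot\omega)$ be bounded. For a large constant $C$, the class $D+tu+Ct^2e$ is forward for all real $t$. Pairing with $\omega^2$ gives $(u\cdot\omega^2)^2\le4C(D\cdot\omega^2)(e\cdot\omega^2)=o(|\omega^2|^2)$.
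\end{proof}

\section{Hyperplane sections which are cones}

This section and the next are purely algebraic. In them $F$ is any integral cubic form for which some $q_A$ is either negative definite, or Lorentzian with $A^3>0$. In particular $u\mapsto q_u$ is injective. For a real or complex linear form $\lambda$, put
\[
\Sigma_\lambda=\{e\in\ker\lambda:\ q_e=0\text{ on }\ker\lambda\}.
\]
Thus $\Sigma_0=0$. For $\lambda\ne0$ and $e\in\Sigma_\lambda$ we write $q_e=2\lambda\mu_e$. Then $e\cdot e'=Q(e,e')\lambda$ on $\Sigma_\lambda$, where $Q(e,e')=\mu_e(e')$. We call $\lambda$ \emph{rational} if $\ker\lambda$ is.

For a subspace $\Sigma$, let $\Sigma^\perp=\{u:u\cdot\Sigma=0\}$. A \emph{triangle} is a subspace $\Sigma\subset V_\C$, spanned by three singular points with non-zero product, such that $V_\C=\Sigma\oplus\Sigma^\perp$.

If $s$ is a complex singular point, its real and imaginary parts are orthogonal and of equal square for every real $q_u$. Taking $u=A$, we see that $s\cdot\bar s\ne0$ unless $s$ is proportional to a real class. Likewise, two non-proportional real singular points have non-zero product.

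\begin{lem}
Suppose that $\lambda,\lambda'$ are not proportional, that $\Sigma_\lambda,\Sigma_{\lambda'}$ have dimension at least two, and that their forms $Q,Q'$ are non-zero. If $\lambda'$ does not vanish on $\Sigma_\lambda$, there is a triangle.
\end{lem}

\begin{proof}
For $e\in\Sigma_\lambda$ and $e'\in\Sigma_{\lambda'}$ we have $Q'(e')\lambda'(e)=2\lambda(e')\mu_e(e')$, and symmetrically. So we can choose $e,e'$ with $\lambda'(e)\lambda(e')\ne0$. Take $s\neq0$ in $\Sigma_\lambda\cap\ker\lambda'$. The identities show that $Q(s)=\mu_s(e')=0$, and then $s\cdot e'=\lambda(e')\mu_s\in\R\lambda'$. Thus $q_s$ is a non-zero multiple of $\lambda\lambda'$. Adding multiples of $s$, we can therefore make $e$ and $e'$ singular. Then $e\cdot e'=\lambda(e')\mu_e=\lambda'(e)\mu_{e'}$. Hence $q_s,q_e,q_{e'}$ are proportional to the pairwise products of $\lambda,\lambda',\mu_e$, and $s,e,e'$ span a triangle.
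\end{proof}

\begin{lem}
A triangle $\Sigma$ can exist only if $q_A$ is Lorentzian. It is then defined over $\Q$, its three singular points are real, and $q_A$ is negative definite on $\Sigma^\perp$.
\end{lem}

\begin{proof}
The projections onto two triangles are self-adjoint for the trilinear form, and so they commute. Since the cubic $x_1x_2x_3$ is not a direct sum, two triangles either coincide or annihilate each other. Hence $\bar\Sigma=\Sigma$, and $\Sigma$ contains a real singular point. Therefore $q_A$ is Lorentzian on $\Sigma$ and negative definite on $\Sigma^\perp$. So $\Sigma$ is unique, hence rational. The component of $A$ in $\Sigma$ has positive cube. This excludes the real form $x(y^2+z^2)$, whose Hessian determinant is $-8x(y^2+z^2)$.
\end{proof}

We use the subspace theorem in the following form \cite{Sch}. If $L_1,\dots,L_r$ are independent linear forms on $\R^r$ with algebraic coefficients and $\epsilon>0$, then the integral solutions of $\prod|L_i(H)|\le|H|^{-\epsilon}$ lie in finitely many proper rational subspaces.

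\begin{lem}
Suppose that there is no triangle, that $\lambda$ is real, and that $Q\ne0$ on $\Sigma_\lambda$. Let $H$ be an unbounded sequence in $\Lambda$, at bounded distance from $\Sigma_\lambda$, with $\lambda(H)=O(|H|^{-2})$. Then $\lambda(H)=0$ for large $n$.
\end{lem}

\begin{proof}
The complex classes $e$ with $e^2\ne0$ and $e\in\Sigma_{e^2}$ form a constructible set defined over $\Q$. Along an arc in it we have $e^2\cdot\dot e=0$, and so $e\cdot\dot e\in\C e^2$. Hence only finitely many hyperplanes $\ker e^2$ occur, and we may take $\lambda$ to have algebraic coefficients.

If $\dim\Sigma_\lambda\ge2$, all conjugates of $\lambda$ vanish on $\Sigma_\lambda$, by Lemma 4.1. So the conjugates of $\lambda(H)$ are bounded, and its norm tends to zero. As the norm has bounded denominator, it vanishes.

Suppose that $\Sigma_\lambda=\R e$ and $\lambda(H)\ne0$. Take a minimal rational subspace containing infinitely many $H$; it contains $e$. Choose algebraic coordinates $L_i$ on it, with $L_2=\lambda$ and $L_i(e)=0$ for $i\ge2$. Then $\prod|L_i(H)|=O(|H|^{-1})$, and the subspace theorem contradicts minimality.
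\end{proof}

\begin{lem}
Let $G=te+r$ be a sequence in $\cH$, where $t>0$, $|r|=o(t)$, and $e\in\Sigma_\lambda$ converges to a class with non-zero square. Put $\theta=e^2\cdot G$ and $\mu=\mu_e/Q(e)$. Then
\[
G^3=(3+o(1))t^2\theta+O(|r|^3),\qquad q_G(u)\le\theta\mu(u)^2+o(|\theta|)|u|^2\quad(u\in\ker\lambda).
\]
\end{lem}

\begin{proof}
The first formula holds because $e\cdot r^2=2\theta\mu(r)$. For the second, write $u=\mu(u)e+u'$. Then $e\cdot u'=0$, so $q_G(u)=\theta\mu(u)^2+q_G(u')$. Choose a bounded $w\in\ker\mu$ with $e^2\cdot w=1$. We have $b=q_G(e,w)\sim t$, while $c=q_G(w)$ and $d=q_G(u',w)$ are $O(|r|)$. So $q_G$ is indefinite on the plane $\langle e,w\rangle$, and non-positive on its orthogonal complement. Projecting $u'$ to the plane gives $q_G(u')\le d^2\theta/(\theta c-b^2)=o(|\theta|)$.
\end{proof}

\section{Cancellation in bounded sums}

\begin{defn}
A \emph{system} is a finite set of sequences $G_j\in V$ and $\ell_j\in V^*$ with the following properties.
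\begin{enumerate}
\item[(S1)] The sum $\sum G_j$ is bounded, $q_{G_j}\le0$ on $\ker\ell_j$, and $\ell_j(G_k)\ge0$ for $k\ne j$.
\item[(S2)] Either $\ell_j(G_j)\ge0$, or $j$ is \emph{fixed}. The latter means that $G_j=a_jE_j$, with $a_j>0$, $E_j$ and $\ell_j$ integral, and $-8\le\ell_j(E_j)<0$.
\item[(S3)] If $j$ is fixed, and $Z$ is an effective combination of the other $E_k$ with $\ell_j(Z)=0$, then $q_{E_j}(E_j+Z)\le9$.
\item[(S4)] No non-trivial effective combination $Z$ of the $E_k$ has $Z^3=0$ and $\ell_k(Z)=0$ for all its components.
\item[(S5)] There is no triangle. There are linear forms $m_n$, non-negative on the $G_j$, whose limit $m$ does not vanish at any real singular point $s$ with $\pm s\in\cH$.
\end{enumerate}
\end{defn}

Given a system, choose a negative set $S$ of fixed indices such that $U_S$ and the $\ell_i$, $i\in S$, are constant. We take $S$ of the largest size possible along any subsequence. Write $\pi=\pi_S$ and $\cA=\cA_S$. The generators $z_k$ are constant, though the $E_k$ need not be.

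Call $T\subset S$ \emph{closed} if $\ell_i(E_k)=0$ whenever $i\in S\setminus T$ and $k\in T$. In that case $U_T$ is constant. The support of an element of $\cA$ is closed. For a linear form $\lambda$, let $T_\lambda$ be the largest closed subset $T$ such that
\[
\lambda(U_T)=0,\qquad U_T\cdot(W_T\cap\ker\lambda)=0.
\]
It exists because these conditions are preserved by unions.

\begin{lem}
Put $T=T_\lambda$.

{\rm(i)} If $g\in W_T\cap\ker\lambda$ and $q_g\le0$ on this subspace, then $q_g\le0$ on $\ker\lambda$.

{\rm(ii)} Suppose that $z\in\cA\cap W_T$, that $\lambda$ vanishes on its components, and that $q_z\ge0$ on $\ker\lambda$. Then $z=0$.

{\rm(iii)} If $\lambda$ is not rational, then $U_T\cdot W_T=0$.
\end{lem}

\begin{proof}
Part (i) is immediate. In (ii), let $z=\sum c_iE_i$ have support $I$, and let $w\in W_I\cap\ker\lambda$. Each $q_{E_i}(w)$ is non-positive, so all of them vanish. Thus $E_i\cdot w=b_i\ell_i$ and $\sum c_ib_i\ell_i=z\cdot w\in\R\lambda$. Restricting to $U_I$ gives $b_i=0$. So $I\subset T$, and $z\in U_T\cap W_T=0$. For (iii), the rational subspace $U_T^\perp\cap W_T$ contains the irrational hyperplane $W_T\cap\ker\lambda$ of $W_T$.
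\end{proof}

For $j\notin S$, let $\lambda_j$ be the direction of $\ell_j$, or zero if $\ell_j=0$. We choose one representative $\lambda$ for each of the subspaces $\ker\lambda_j$, and say that $j$ \emph{belongs to} $\lambda$. Put
\[
T_j=T_{\lambda_j},\qquad G_j'=\pi_{T_j}G_j,\qquad E_j'=\pi_{T_j}E_j.
\]
By \eqref{proj}, $q_{G_j'}\le0$ on $W_{T_j}\cap\ker\ell_j$. Define $N'\in U_S$ by $\sum G_j=\sum_{j\notin S}G_j'+N'$. Since $\ell_i(G_j')\ge0$ for $i\in S$, the class $N'$ is at bounded distance from $\cA$.

Put $\epsilon_j=1+a_j/|\ell_j|$ if $\ell_j(G_j')<0$, and $\epsilon_j=1$ otherwise. The sign conditions and the boundedness of the sum give
\begin{equation}\label{signs}
|\ell_j(G_k')|+|\ell_j(N')|\lesssim\epsilon_j|\ell_j|,\qquad |m_n(G_k')|+|m_n(N')|\lesssim1\qquad(j,k\notin S).
\end{equation}
In particular $G_j'$ is within $O(\epsilon_j)$ of $W_{T_j}\cap\ker\ell_j$, so that
\begin{equation}\label{cube}
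(G_j')^3\lesssim\epsilon_j|G_j'|^2.
\end{equation}

\begin{lem}
Suppose that $\ell_j(E_j')<0$, and that $E_j'$ is unbounded and at bounded distance from $\Sigma_{\lambda_j}$. If its direction $e$ has $e^2\ne0$, then $e^2\cdot E_j'\le0$ for large $n$.
\end{lem}

\begin{proof}
We omit the index $j$, and suppose that $\theta=e^2\cdot E'>0$. If $\ell$ were bounded, it would be a multiple of $\lambda$, giving $q_{E'}(e)\le0$. So $\ell$ is unbounded, and $E'$ is within $o(1)$ of $W_T\cap\ker\ell$. Hence $(E')^3\le o(|E'|^2)$, and $\theta\to0$ by Lemma 4.4. As $E'$ lies in a fixed lattice, $\lambda$ is not rational. Thus $U_T\cdot W_T=0$.

Let $I\subset T$ index the unbounded coefficients of $E'-E$. Since $\ell(E'-E)<8$, the form $\ell$ vanishes on $U_I$. So $E''=\pi_IE$ satisfies $(E'')^3\le q_E(E'')\le9$, by (S3). The effective combination $E'-E''$ has bounded coefficients outside $I$. Each $\ell_i$, $i\in T$, is therefore bounded on it, and so its class is bounded. As $E'$ annihilates $U_T$, we get $(E')^3=(E'')^3+O(1)$. Now Lemma 4.4 gives $\theta=O(|E'|^{-2})$, contradicting Lemma 4.3.
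\end{proof}

\begin{prop}
In any system, each $G_j'$ is at bounded distance from $\Sigma_{\lambda_j}$. The sum of the $G_j'$ belonging to any one $\lambda$ is bounded.
\end{prop}

\begin{proof}
Call a fixed index $j\notin S$ \emph{tame} if $\ell_j$ and $E_j'$ are both bounded. Let $R$ be the largest of the following numbers: $|N'|$; the norms $|G_j'|$ for tame $j$; the distances from $G_j'$ to $\Sigma_{\lambda_j}$; and, for each $\lambda$, the norm of the sum of the non-tame $G_j'$ belonging to $\lambda$. We suppose that $R\to\infty$ and seek a contradiction.

\smallskip
\emph{Step 1: the limiting relation.} Call $j$ \emph{large} if $|G_j'|/R\to\infty$. The direction $e_j$ of $G_j'$ then lies in $\Sigma_{\lambda_j}\cap W_S$, since $0\le\ell_i(G_j')\lesssim R$ for $i\in S$. Also $m(e_j)=0$, so $e_j^2\ne0$ by (S5). For large $j$, write $G_j'=\sigma_j+O(R)$ with $\sigma_j\in\Sigma_{\lambda_j}\cap W_S$. For other $j$, put $\sigma_j=0$. Set
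\[
g_j=\lim(G_j'-\sigma_j)/R,\qquad\sigma^\lambda=\lim\sum_{j\text{ belongs to }\lambda}\sigma_j/R,\qquad u=\lim N'/R\in\cA.
\]
Then
\begin{equation}\label{rel}
\sum g_j+\sum\sigma^\lambda+u=0.
\end{equation}
Let $I$ be the support of $u$. We have $u=\sum(\pi g_j-g_j)$, and each term lies in $\cA$, so is supported on $I$.

We claim that $q_{g_j}\le0$ on $W_{T_j}\cap\ker\lambda_j$. This is clear unless $j$ is large. For large $j$ we apply Lemma 4.4 in $W_{T_j}$, and need only that $\theta\le o(R)$. If $\epsilon_j=o(R)$, this follows from \eqref{cube}. Otherwise $\ell_j(E_j')<0$ and $a_j\gtrsim R$, so $E_j'$ is at bounded distance from $\Sigma_{\lambda_j}$. Either it is constant and lies in $\Sigma_{\lambda_j}$, or Lemma 5.3 applies. In both cases $\theta\le0$.

\smallskip
\emph{Step 2: the linear forms vanish on the relation.} Call $j$ \emph{active} if it is large or $g_j\ne0$. Let $k$ be large, with $|G_k'|$ maximal among the indices belonging to $\lambda_k$. We claim that $\lambda_j(e_k)=0$ for all active $j$.

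If $j$ is not large, then $\epsilon_j\lesssim R$ and we use \eqref{signs}. If $j$ is large, then $\epsilon_j=o(|G_j'|)$, as $j$ is not tame. So \eqref{signs} proves the claim when $|G_j'|\lesssim|G_k'|$. In the remaining case it gives $\lambda_k(e_j)=0$. Then $e_j^2\cdot e_k=0$, which is again the claim.

Every summand $g$ in \eqref{rel} therefore has $q_g(e_k)\le0$, and equality must hold. Since $e_k^2$ is a non-zero multiple of $\lambda_k$, this form vanishes on all the summands, and on $U_I$.

Let $g^\lambda$ be the sum of $\sigma^\lambda$ and the non-tame $g_j$ belonging to $\lambda$. If $j$ is active, but neither large nor tame, then $\epsilon_j=o(R)$. By \eqref{signs}, $\lambda_j$ vanishes on $u$, on all $g^\lambda$, and on $g_k$ whenever $k$ is not large. It vanishes on $U_I$ too, by \eqref{cow}, because the non-zero coefficients of the constant class $u\in\cA$ are bounded away from zero.

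Lemma 5.2(i) now shows that $q_{g_j}\le0$ on $\ker\lambda_j$ for every non-tame $j$. Let $W$ be the intersection of $W_S$ with the $\ker\lambda_j$ for active $j$. The quadratic forms of the summands in \eqref{rel}, and of the $E_i$ for $i\in I$, are non-positive on $W$. Hence they vanish there.

\smallskip
\emph{Step 3: no tame index is active.} If $j$ is tame, the maximality of $S$ gives $\ell_j(\pi E_j)\ge0$. So $\ell_j$ is non-negative on every $\pi G_k$, and hence bounded on each. If $j$ were active, we would have $a_j\to\infty$. These remarks and Step 2 would then put the effective class $Z=\pi E_j$ in $W$, with $Z^3=0$. This contradicts (S4).

\smallskip
\emph{Step 4: conclusion.} For $w\in W$ we have $g^\lambda\cdot w\in\R\lambda$, and $E_i\cdot w\in\R\ell_i$ for $i\in I$. Multiply \eqref{rel} by $w$ and restrict to $U_I$. Since the $\ell_i$ are independent there, we get $U_I\cdot W=0$.

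The classes $h^\lambda=\pi g^\lambda$ lie in $W\cap\ker m$ and have sum zero. They satisfy $h^\lambda\cdot W\subset\R\lambda$, and $q_{h^\lambda}\le0$ on $\ker\lambda$. Two of them with different indices have product zero, and so $(h^\lambda)^2=0$. They therefore lie on one line. If they were not all zero, both half-lines would lie in $\cH$, contrary to (S5).

Thus $-g^\lambda\in\cA\cap W_{T_\lambda}$, and Lemma 5.2(ii) gives $g^\lambda=0$. It follows that $u=0$, and that each $q_{g_j}$ vanishes on $\ker\lambda_j$, so that $g_j\in\Sigma_{\lambda_j}$. All the numbers in the definition of $R$ are therefore $o(R)$, which is absurd.
\end{proof}

\section{Singular points of rank at most two}

We return to a sequence of \CY threefolds as in Section 3, and assume that \emph{none of them is fibred}. Our aim is to verify (S5). By \emph{re-marking} we mean composing the identifications of lattices with automorphisms of $(\Lambda,F,\Omega)$, which may depend on $n$.

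Call a real singular point $s$ \emph{special} if $\pm s\in\cH$ and $s\cdot\omega^2>0$; the last condition only fixes its sign. Then $q_s$ is a product of two real linear forms. Also $s\in\Ob$, since $q_{\omega+ts}$ is negative definite on $\ker(s\cdot\omega)/\R s$ for $t\ge0$.

If $\dim\Sigma_\lambda\ge2$, then $q_G$ is degenerate whenever $\lambda(G)=0$. On the other hand $q_{P+t\omega}$ is Lorentzian for $P$ movable and $t>0$, by (b). So we may choose the sign of $\lambda$ to make it positive on $\Omega$ and non-negative on movable classes. Lemma 3.2 now shows that \emph{rational special points are big, as are the non-zero rational points of such a cone $\Sigma_\lambda\cap\Ob$}.

Let $\Sigma$ be a subspace spanned by special points. Put $K=\Sigma^\perp$ and $\bar K=K/(K\cap\Sigma)$. The cubic descends to $\bar K$, and $q_\omega$ is negative definite on $\bar K$. By (b),
\begin{equation}\label{K}
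q_G\le0\text{ on }K\quad\text{for all }G\in\cH\setminus K.
\end{equation}
Call a prime divisor \emph{vertical} if its class is in $K$, and let $U$ be the span of such classes.

\begin{lem}
Suppose that $\Sigma$ contains a big class $L$.

{\rm(i)} The cubic on $\bar K$ has no real singular point. Hence $z^3<0$ for any non-zero $z\in\bar K$ with $q_z\le0$ on $\bar K$.

{\rm(ii)} The vertical primes form a negative set and give a basis of $\bar K$. Some combination $Z_1$ in the corresponding cone $\cA$, with all coefficients positive, has $q_{Z_1}$ positive definite on $\bar K$.

{\rm(iii)} If $x\in\Sigma\cap\Ob$ and $u,u'\in U$, then $\vol(\omega+u)^2\vol(x+u')\le(x\cdot\omega^2)^3$.
\end{lem}

\begin{proof}
A vertical prime $E$ is not movable. For otherwise $E$ would be forward and orthogonal to the special points in $\Sigma$, so it would span $\Sigma$. It would then be big and movable with square zero, contrary to \eqref{grad}. By Lemma 2.1(ii), $\ell_E$ vanishes on $\Sigma$. Write $L$ as ample plus effective, and let $Z_1$ be the vertical part. Then $\ell_E(Z_1)<0$ for every vertical $E$, and $q_{Z_1}$ is positive definite on $\bar K$ by \eqref{K}.

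For $h\in K\setminus\Sigma$, the non-zero form $-h^2$ vanishes on the big class $L$, so it is negative on some prime. By \eqref{K} that prime is vertical. Hence $h$ is not singular in $\bar K$, and it is not a common zero of the $\ell_E$. This proves (i) and (ii).

In (iii) we may increase $u$ to $tZ_1$ with $t\gg0$. The negative part of $\omega+u$ then consists of all the vertical primes, and its movable part is $\omega+Z$ with $Z$ effective and vertical. The flopping curves lie in vertical primes, so inductively $\Sigma$ is trivial on them. By \eqref{grad}, $g_{\omega+u}(x+u')=x\cdot\omega^2$, which gives (iii).
\end{proof}

We now treat three cases in turn.

\begin{prop}
If there is a triangle $\Sigma$, then $\vol(D)$ is bounded after re-marking.
\end{prop}

\begin{proof}
Use the three special points as a basis of $\Sigma$. The component $\xi$ of $\omega$ in $\Sigma$ lies in $\Ob$ and has positive coordinates $\xi_i$. It is big, so $U=K$, and Lemmas 3.1 and 6.1 give
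\[
\vol(x+u')\lesssim\xi_1\xi_2\xi_3\Big(\sum x_i/\xi_i\Big)^3\qquad(x\in\Sigma\cap\Ob,\ u'\in K).
\]
The cubic on $\Sigma$ is a multiple of the norm form of a product of totally real fields. By Dirichlet's unit theorem, we can re-mark so that the $\xi_i$ in each Galois orbit are comparable. Take for $x$ a fixed non-zero integral class in $\Ob$ supported on the orbit of the largest $\xi_i$. It is big, so Lemma 2.2 shows that all three $\xi_i$ are comparable. Now take $x+u'=D$.
\end{proof}

For the rest of this section we assume that there is no triangle.

\begin{prop}
Suppose that $\lambda$ is real and $Q$ is indefinite on $\Sigma=\Sigma_\lambda$. Then $\lambda$ is rational and $\dim\Sigma=2$. If the two special rays in $\Sigma$ are rational, then $m$ does not vanish on $\Sigma$. Otherwise we can re-mark so that $m$ is positive on both rays.
\end{prop}

\begin{proof}
Since $q_\omega=\lambda(\omega)Q$ on $\Sigma$, the form $Q$ is Lorentzian, with forward cone $\Sigma\cap\Ob$. Put $V'=\bigcap_{e\in\Sigma}\ker\mu_e$. Then $V=\Sigma\oplus V'$, $K=V'\cap\ker\lambda$, and
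\[
F(x+A)=3\lambda(A)Q(x)+A^3\qquad(x\in\Sigma,\ A\in V').
\]
When $\lambda(A)>0$, the form $q_{x+A}$ is Lorentzian if and only if
\[
\Theta=Q(x)\lambda^2/\lambda(A)-q_A
\]
is positive definite on $V'$. If $q_A$ is negative definite on $K$, this holds once $Q(x)$ is large.

\smallskip
\emph{The form $\lambda$ is rational.} Otherwise let $\lambda'$ be a non-proportional conjugate. By Lemma 4.1, $\Sigma_{\lambda'}$ annihilates $\Sigma$. If $\ker\lambda'$ were not real, $\Sigma_{\lambda'}$ would also annihilate its complex conjugate, which is impossible as $q_\omega$ is definite on $K$. So we may take $\lambda'$ real.

Work on a single threefold, and take $0\ne x'\in\Sigma_{\lambda'}$. The form $q_{x'}$ is indefinite on $K$. So for some $B=\omega+tx'$, the form $q_B$ is negative semi-definite on $K$, with a null vector $h\ne0$. A vertical prime $E$ is rational, so it annihilates $x'$. Thus $q_E(B)>0$ and $q_E(B,h)=0$, giving $q_E(h)\le0$. By \eqref{K}, $-h^2$ is non-negative on all primes.

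Fix $L\in\Sigma\cap\Ob$ with $Q(L)>0$. Since $h^2$ vanishes on $B+rL$, this class has volume zero. As $\vol$ is locally Lipschitz and homogeneous, $\vol(B+rL+\epsilon\omega)\le C\epsilon r^2$ for $r\ge1$ and $0<\epsilon\le1$. But for fixed $\epsilon$ and large $r$ this class is in $\Omega$, with cube at least $\lambda(\omega)Q(L)r^2$. For small $\epsilon$ this contradicts Lemma 3.1.

\smallskip
If $\dim\Sigma\ge3$, then $\lambda\ge0$ on $\cH$, so no point of $\Sigma$ would be big. Hence $\dim\Sigma=2$, and $U=K$. Write $\omega=x+A$. If the special rays are irrational, use automorphs of $Q$ to re-mark so that $|x|^2\asymp Q(x)$. In either case there is a non-zero integral $L\in\Sigma\cap\Ob$ with $Q(L,x)\lesssim Q(x)^{1/2}$.

We claim that $Q(x)\lesssim\lambda(A)^2$. Fix $A_0\in V'$ with $\lambda(A_0)=1$ and $q_{A_0}$ negative definite on $K$. If the claim fails, the segment from $\omega$ to $x+\lambda(A)A_0$ lies in $\Omega$, because $\Theta$ is affine and $F$ is concave along it. Its end point has cube $\asymp\lambda(A)Q(x)$. Lemmas 3.1 and 6.1 then give $\vol(L)\lesssim\lambda(A)/Q(x)^{1/2}\to0$, contrary to Lemma 2.2.

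Since $\omega^3>0$, the claim and Lemma 6.1(i) give $|A|\lesssim\lambda(A)$. So $|\Theta|\lesssim\lambda(A)$ and $\Theta(A)<4\lambda(A)Q(x)$. By Cauchy--Schwarz for $\Theta$, we get $|A^2|\lesssim\lambda(A)Q(x)^{1/2}$, and hence $|\omega^2|\lesssim\lambda(A)|x|$. The restriction of $\omega^2$ to $\Sigma$ is $2\lambda(A)Q(x,\cdot)$, and the assertions about $m$ follow.
\end{proof}

\begin{prop}
If $s$ is an integral special point, then $m(s)>0$.
\end{prop}

\begin{proof}
Suppose that $m(s)=0$, and take $\Sigma=\R s$. Let $y:V\to V/K$ be the projection, and let $q$ be the form induced by $q_s$ on $V/K$. It is Lorentzian of rank one or two.

\smallskip
\emph{Step 1: the vertical primes.} Write $Z_1=\sum c_iE_i$ and $\ell_i=\ell_{E_i}$. For any sequence $t>0$, the classes $tc_iE_i$ and the class $-tZ_1$, the latter with linear form zero, make up a system in $\bar K$. Indeed (S4) holds by negativity, and (S5) by Lemmas 4.2 and 6.1. By Proposition 5.4, $tZ_1$ is at bounded distance from $U_{T_0}$. Letting $t$ grow fast enough, we see that $T_0$ contains every vertical prime. So the forms $\ell_i|_K$ are constant.

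From now on $\pi$, $W$, $\cA$ and $z_k$ refer to the set of all vertical primes, in $V$. The $z_k$ are constant modulo $s$, and $y$ identifies $W/\R s$ with $V/K$. Using $Z_1$ for one value of $n$, we obtain a sequence $Z_0\in\cA$, constant modulo $s$, with $q_{Z_0}$ positive definite on $\bar K$.

\smallskip
\emph{Step 2: the form $m$.} Let $\hat y$ be the direction of $y(\omega)$. We claim that $m$ is a positive multiple of $q(\hat y,\cdot)$. If $y(v)\ne0$, then $q(\hat y)=0$ because $m(s)=0$, and Lemma 3.3 applies. If $y(v)=0$, then $v\in\R s$ by Lemma 6.1(i). Rescale so that $\omega=s+\delta$, with $\delta\to0$ in a fixed complement of $s$. We have $3q(y(\delta))+\delta^3>0$, so Lemma 6.1(i) gives $|\delta|^3\lesssim|y(\delta)|^2$. Thus $\omega^2=2s\cdot\delta+o(|y(\delta)|)$, which proves the claim.

\smallskip
\emph{Step 3: the decomposition of $s$.} Let $G_0=P(s)$, and let $G_1,\dots,G_r$ be the non-vertical components of $N(s)$. With $H_j=\pi G_j$ and $a_0=1$, we have
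\[
s=\sum a_jH_j,\qquad a_j\ge\kappa^{-1}.
\]
The $H_j$ are pseudo-effective and lie in a fixed lattice. They satisfy $y(H_j)\ne0$ and $H_j\cdot\omega^2=o(|\omega^2|)$. Write $G,H$ for one of these pairs, and $\ell$ for $G_0\cdot\omega$ or $\ell_G$ as appropriate. We claim that
\begin{equation}\label{soft}
q_G(G+u)\lesssim1+|q(y(G))|\quad\text{for }0\le u\le H-G,
\end{equation}
where the inequalities on $u$ refer to coefficients. In particular $H^3\lesssim1+|q(y(H))|$.

If $\ell(s)\ne0$, then $t=\ell(G+u)/\ell(s)$ is bounded. This follows from $a_j\ell(H_j)\le\ell(s)$, together with $\ell(G_0)\ge0$ or $\ell(G_j)\ge-8$. Now $q_G(G+u-ts)\le0$ gives \eqref{soft}. If $\ell(s)=0$, then $G$ is prime and $\ell$ is proportional to $s\cdot G$. So $\ell$ vanishes on $U$, and Lemma 2.1(iii) applies. In this case $q(y(G))\ne0$, since $\ell(G)\ne0$.

\smallskip
\emph{Step 4: rank one.} Take $q=y^2$, and choose a coordinate $x$ on $W$ with $x(s)=1$ and $F=3xy^2$. Then $x(H_j)\lesssim1$, $\sum a_jx(H_j)=1$ and $\sum a_jy(H_j)=0$. Consider the two indices for which $a_jy(H_j)$ is largest and smallest. For them $x(H_j)\gtrsim-|y(H_j)|$. After division by $|y(H_j)|$, we get two pairs $G,H$ with $y(H)=\pm1$ and $H^3=O(1)$, for which the left side of \eqref{soft} is bounded above. Modulo $s$ we have $H=\pm w$ for a single class $w$. We shall show that $q_w$ is bounded on $\bar K$.

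Write $Z=H-G=\sum c_iE_i\in\cA$. Since $q_Z(H)=H^3-q_G(H)$ is bounded below, \eqref{cow} gives $c_kq_{z_k}(w)=O(1)$. By \eqref{K}, $q_H\le q_Z$ on $K$. If $c_k$ and $c_l$ are bounded, then $q_Z$ is bounded above on $\langle z_k,z_l\rangle$: projecting $Z$ along the other $E_i$ can only increase the form there, and gives a class bounded modulo $s$. If $c_k\ge1$, apply \eqref{soft} at $H-z_k$, where $q_Z\le c_kq_{z_k}$. This gives $(1+2c_k)q_H(z_k)\lesssim1+c_k$. Using both pairs, we find that every $q_w(z_k)$ is bounded. So is $q_w(z_k,z_l)$, if $c_k$ and $c_l$ are bounded for both pairs.

Suppose then that $c_k\to\infty$ for one pair. We may assume that the coefficient $c$ of $E_l$ in $z_k$ is at most one; otherwise $c_l\to\infty$ too, and we interchange $k$ and $l$. The class $Z'=z_k-cz_l$ is effective and does not involve $E_l$. So $q_{Z'}\le0$ on $\langle w,z_l\rangle$, with $q_{Z'}(w)\ge q_{z_k}(w)$ and $q_{Z'}(z_l)$ both bounded. By Cauchy--Schwarz, $q_w(Z',z_l)$ is bounded, and hence so is $q_w(z_k,z_l)$.

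Thus $q_w$ is bounded on $\bar K$, and $w$ is bounded modulo $s$. The class $H$ with $y(H)=-1$ has bounded cube, so it is itself bounded. By Step 2, $H\cdot\omega^2<0$ for large $n$, a contradiction.

\smallskip
\emph{Step 5: rank two, $q(\hat y)>0$.} We have $q_{Z_0}\le0$ on $W$. Applied over the two null lines of $q$, where multiples of $q_s$ do not contribute, this shows that $W$ is bounded as a graph over $V/K$. Hence the $\ell_i$ are constant. Since $q_{z_k}\le0$ on $W$ and $q$ is indefinite, the $z_k$ are bounded. So $U$ is constant. These remarks hold whenever the rank is two.

If $q(\hat y)>0$, we are in the case $\omega=s+\delta$ of Step 2. There is $u\in U$ with
\[
\omega+u=(1+o(1))s+\delta',\qquad|\delta'|\lesssim|y(\delta)|,\qquad q_{\delta'}(h)\le-|y(\delta)||h|^2\quad(h\in\bar K).
\]
The form $q_{\omega+u}$ is negative definite on $\ker(s\cdot\omega)/\R s$, and $(\omega+u)^3\asymp|y(\delta)|^2$. As in Proposition 6.3, the segment from $\omega$ to $\omega+u$ lies in $\Omega$. Lemmas 3.1 and 6.1 give $\vol(s)\lesssim|y(\delta)|^2\to0$, contrary to Lemma 2.2.

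\smallskip
\emph{Step 6: rank two, $q(\hat y)=0$.} Choose constant real coordinates on $W$ with $s=(1,0,0)$, $q=2y_1y_2$, $m=y_2$ and
\[
F=6xy_1y_2+C,\qquad C=\alpha y_1^3+\beta y_2^3.
\]
Let $H=(x,y_1,y_2)$ be one of the $H_j$. Evaluating $q_H$ at $(0,y_1,-y_2)\in\ker(s\cdot H)$, and using Step 3, we obtain
\begin{equation}\label{core}
C\le2xy_1y_2,\qquad4C\le6xy_1y_2+C\lesssim1+|y_1y_2|.
\end{equation}
So $|x|\lesssim1+|C|/|y_1y_2|$ when $y_1y_2\ne0$. We cannot have $|H|\lesssim|y_2|$, since $H\cdot\omega^2=o(|\omega^2|)$. Hence either $y_2=o(y_1)$ or $y_1=o(y_2)$; we say that $H$ has type one or type two respectively. By \eqref{core} and integrality, $\alpha y_1\le0$ for type one, and $\beta y_2\le0$ for type two.

If $\beta=0$, type two does not occur. For $y_1\ne0$ would give $|H|\lesssim|y_2|$. If $y_1=0$, then $\ell(s)\ne0$, and $H-ts\in\ker\ell$ with $t$ bounded. This vector is isotropic for $q_H$, so $H\cdot(H-ts)=(2x-t)\,s\cdot H$ is a multiple of $\ell$ on $W$. As it vanishes on $s$, we get $2x=t$, and again $|H|\lesssim|y_2|$.

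Now divide the relation $\sum a_jy(H_j)=0$ by the norm of its largest term. The limits of the terms of type two lie on one half-line. So type one occurs with both signs of $y_1$, and therefore $\alpha=0$. For type one, \eqref{core} then gives $xy_2/y_1=o(|y_1|)$.

Put $\lambda=y_2$, $w=(0,1,0)$ and $T=T_\lambda$, defined as in Section 5 using the vertical primes. For $H$ of type one, write $G'=\pi_TG=H-Z'$, with $Z'\in\cA\cap W_T$. On $W_T\cap\ker(s\cdot G)$ we have $q_{G'}\le0$, and $xq_s$ has norm $o(|y_1|)$. Divide $G'-xs$ by $\max(|y_1|,|Z'|)$ and pass to the limit. By Lemma 5.2(i), we obtain a non-zero class $cw-z$ whose quadratic form is non-positive on $\ker\lambda$, with $z\in\cA\cap W_T$. By Lemma 5.2(ii), $c\ne0$.

Both signs of $c$ occur, so we have such classes $w-z$ and $-w-z'$. Lemma 5.2(ii) gives $z+z'=0$, so $z=z'=0$ and $w\in\Sigma_\lambda$. Also $s\in\Sigma_\lambda$ and $s\cdot w\ne0$. But $m=\lambda$ vanishes on $\Sigma_\lambda$, contradicting Proposition 6.3.
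\end{proof}

\begin{cor}
If there is no triangle, then after re-marking $m$ is positive at every special point.
\end{cor}

\begin{proof}
Suppose that $s,s'$ are singular, that $q_s,q_{s'}$ have rank at most two, and that $\lambda=s\cdot s'\ne0$. Then $\lambda$ divides both forms, and $s,s'\in\Sigma_\lambda$.

Let $s$ span an irrational special ray, and let $s'$ be a non-proportional conjugate. Either $s'$ is proportional to a real class and $s\cdot s'\ne0$, or else $s'\cdot\bar s'\ne0$. Conjugating back in the second case, we see that $s$ lies in a plane $\Sigma_\lambda$ as in Proposition 6.3.

A special point outside this plane would make the other factor $\mu_s$ of $q_s$ rational, again by Proposition 6.3. This is impossible, since $\Sigma_\lambda\cap\ker\mu_s=\R s$. So Proposition 6.3 deals with all the special points. If there is no irrational special ray, we use Proposition 6.4.
\end{proof}

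\section{Proof of Theorem 0.1}

Suppose the theorem fails. By Theorem B, there is a sequence of non-fibred threefolds with the given cubic form, no subsequence of which is bounded. We re-mark as in Proposition 6.2 or Corollary 6.5.

Let $B$ be a sequence of big integral classes, and $\tau\ge0$ a sequence such that $\tau\omega+B$ is bounded. Write $B=P+\sum a_jE_j$. Attach to $\tau\omega$, $P$ and $a_jE_j$ the linear forms $\omega^2$, $P\cdot\omega$ and $\ell_{E_j}$. If there is no triangle, we obtain a system, by Lemmas 2.1 and 2.3 and Corollary 6.5.

\begin{prop}
Suppose there is no triangle. Let $G=\tau\omega$, or let $\tau=0$ and $G=P$. If $G$ is unbounded, its direction $p$ cannot be forward for all large $n$.
\end{prop}

\begin{proof}
Suppose that it is. Let $G$ belong to $\lambda$, put $T=T_\lambda$, and write $e=\pi_Tp=p+z$ with $z$ effective. Then $e\cdot\omega^2>0$. By Proposition 5.4, $e\in\Sigma_\lambda$, and so $e\cdot U_T=0$. If $q_\omega(z)>0$, then $z$ is forward and $0<q_\omega(p,z)=-q_\omega(z)$, which is absurd. Hence $q_\omega(e)=q_\omega(p)-q_\omega(z)\ge0$, and $e$ is forward.

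Since $m(e)=0$, we have $e^2\ne0$, and we may take $\lambda=e^2$. This form has no zero $A\in\Omega$, since there we would have $q_A(e)=q_A(e,A)=0$. So it is positive on $\Omega$. Scale $e$ so that $\lambda(D)=1$, and put $\mu=\mu_e$. We have $e\cdot v\cdot D>0$, so Lemma 3.3 makes $m$ proportional to $\lambda(v)\mu+\mu(v)\lambda$. From $m(e)=0$ we deduce that
\[
\lambda(v)=0,\qquad\mu(v)>0,\qquad\omega^2/(D\cdot\omega^2)\to\lambda.
\]
Thus $\Sigma_\lambda\subset\ker m$ contains no singular point, and so $\Sigma_\lambda=\R e$. The Hodge inequality for $q_D$ gives $D\cdot v^2\le\mu(v)^2$.

By Proposition 5.4, some other member of the system belongs to $\lambda$, and its projection is $-t'e+O(1)$ with $t'\to\infty$. Let $G_1$ be the corresponding class $P$ or $E_j$, let $\ell$ be its linear form, and put $H=\pi_TG_1$. By Lemma 2.2, $H$ lies in a fixed lattice and $H=-te+O(1)$ with $t>0$. We have $H\cdot\omega^2>0$. This forces $t\to\infty$, since a bounded $H$ would be a negative multiple of $e$.

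If $\lambda$ is irrational or $\lambda(H)=0$, then $H\cdot U_T=0$. So $H\in\cH$, and Lemma 4.4 gives
\[
0<H\cdot\omega^2\le(\mu(v)^2+o(1))\lambda(H)-(2\mu(v)+o(1))\,t\lambda(\omega).
\]
Otherwise $|\lambda(H)|\gtrsim1$, and
\[
0<H\cdot\omega^2=(1+o(1))(D\cdot\omega^2)\lambda(H)-2t\lambda(\omega)\mu(\omega).
\]
In both cases,
\begin{equation}\label{pos}
\lambda(H)\mu(\omega)\ge(2-o(1))\,t\lambda(\omega)>0.
\end{equation}

If $H^3\le0$, Lemma 4.4 gives $\lambda(H)=O(t^{-2})$, and Lemma 4.3 contradicts \eqref{pos}. So $q_{G_1}(H)\ge H^3>0$. Since $G_1\cdot e=H\cdot e$, \eqref{pos} also gives
\[
q_{G_1}(e)>0,\qquad q_{G_1}(e,\omega)>0,\qquad q_{G_1}(e,H)<0.
\]
Thus $H$ and $\omega$ lie in opposite components of $\{q_{G_1}>0\}$, and $\ell(H)<0$. So $G_1$ is one of the $E_j$, and Lemma 5.3 contradicts \eqref{pos}.
\end{proof}

\begin{proof}[Proof of Theorem 0.1]
Put $P=P(D)$ and $g=g_D$. We first show that
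\begin{equation}\label{last}
\vol(D)\lesssim|P|.
\end{equation}
If there is a triangle, $\vol(D)$ is even bounded, by Proposition 6.2. Suppose there is none, and let $\tau_0$ be the largest number for which $D-\tau_0\omega$ is pseudo-effective. For a large constant $k$, an integral class $B$ nearest to $kD-\tau_0\omega$ is big, since $\Omega$ consists of big classes. As $v$ is forward, Proposition 7.1 shows that $\tau_0$ is bounded. By \eqref{grad},
\[
\vol(D)=3\int_0^{\tau_0}g_{D-t\omega}(\omega)\,dt\le3\tau_0\,g(\omega)\le3\tau_0\,P^2\cdot\omega\le3\tau_0\,P\cdot D\cdot\omega,
\]
which proves \eqref{last}. If $P$ is bounded, Proposition 1.1 applied to $\kappa P$ shows that our threefolds form a bounded family. So $P$ is unbounded; let $p$ be its direction.

We now use an estimate from \cite{Li2}, \S4.1. Since $g\ge0$ on $\Omega$, we have $|g|\lesssim g(D)=\vol(D)$. Taking traces in \eqref{grad} gives $\sum|\gamma(P)||\gamma|^2\lesssim|P|$. So the terms with $|\gamma|>M$ contribute $O(M^{-3})$ to the expression for $P^2/|P|^2$ in \eqref{grad}. In the limit,
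\[
p^2=\sum b_\gamma\gamma,\qquad b_\gamma>0,
\]
an absolutely convergent sum over integral forms $\gamma$ with $\gamma(p)<0$, each positive on $\omega_n$ for large $n$. In finite dimension, such a sum is a finite non-negative combination of its terms. Hence $p^2\cdot\omega_n\ge0$ for large $n$, and either $p$ or $-p$ is forward. Moreover $p^3=0$ implies $p^2=0$.

If there is a triangle, then $g$ is bounded, and \eqref{grad} gives $q_p\le0$. Then $p\cdot\omega=0$, which is impossible.

If there is no triangle, Proposition 7.1 shows that $-p$ is forward. For $A\in\Omega$ we have $P\cdot\omega\cdot A\ge0$, and so $q_A(p,v)\ge0$. Take for $A$ one of the $\omega_n$. Both $-p$ and $v$ are forward for $q_A$, so they are proportional: $p=-v$. As $p^3\le0$ and $m(p)=0$, we have $v^3=0$, and therefore $v^2=0$. So $v$ is a special point with $m(v)=0$, contradicting Corollary 6.5.
\end{proof}

\end{document}
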